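\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title{H\"older reflections of 3-manifolds are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every two-dimensional component of the fixed set of a H\"older continuous involution of a closed 3-manifold is tame, whatever the exponent. In particular, every H\"older reflection of $S^3$ is conjugate to a linear one.
\end{abstract}

\section{Introduction}

A \emph{reflection} of $S^3$ is an involution whose fixed set is a 2-sphere. In 1952, Bing \cite{Bi52} constructed a reflection whose fixed sphere is wild, and Alford \cite{Al} later found uncountably many inequivalent ones. Heinonen and Semmes \cite[Question 26]{HS} asked whether a wild reflection can be quasiconformal. Hamilton announced a negative answer (see \cite{Ha}), but the survey \cite{DPT} records no complete published proof. Onninen and Pankka \cite{OP} showed that wild reflections exist in $W^{1,p}$ for $p<2$.

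Two results bear directly on this problem. Grillet \cite{Gr} proved that finite cyclic actions on closed 3-manifolds by $(1+\frac1{4000})$-bilipschitz maps are conjugate to smooth actions. Freedman and Starbird \cite{FS} proved that every conjugate of Bing's involution has a nearly exponential modulus of continuity, so that none is H\"older. The first result needs a map very close to an isometry. The second uses the particular nested tori of Bing's example and its ramified versions.

The Gap Conjecture of \cite{FS} predicts that every finite group action on a 3-manifold with subexponential modulus of continuity is smoothable. We prove the H\"older case of this conjecture for all reflections.

\begin{theorem}\label{main}
Let $\sigma$ be an involution of a closed smooth 3-manifold $M$ which is $\alpha$-H\"older for some $\alpha>0$. Then every two-dimensional component of the fixed set of $\sigma$ is tame.
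\end{theorem}

\begin{corollary}\label{cor}
Every orientation-reversing H\"older involution of a closed oriented 3-manifold is conjugate to a smooth involution. Every H\"older reflection of $S^3$ is conjugate to a linear reflection.
\end{corollary}

Quasiconformal maps are H\"older \cite{Ge}, so the corollary contains a negative answer to the question of Heinonen and Semmes. No weak differentiability is assumed, and the proof is essentially combinatorial. It concerns the following objects.

A \emph{symmetric link} consists of a diffeomorphism $\tau$ of $S^3$, an invariant open set $\Omega$ on which $\tau$ is an involution fixing a surface, and a smooth link $L\subset\Omega$ each of whose components is $\tau$-invariant. A \emph{stack of length $N$} for it consists of an invariant open set $O\subset\Omega$, a smooth annulus $A\subset O\setminus L$ disjoint from $\tau A$, and disjoint smooth disks $D_1,\dots,D_N\subset O$, such that:
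\begin{itemize}
\item the core of $A$ is not null-homotopic in $O\setminus L$;
\item $D_i\cap(A\cup\tau A)=\partial D_i$ is a core circle of $A$, and all the disks are attached on the same side of $A$;
\item the disks are transverse to $L$, and no component of $L$ meets two of them.
\end{itemize}
The points of $L\cap D_i$ are called \emph{punctures}.

Section \ref{reduction} reduces Theorem \ref{main} to two propositions. The first one, proved in Section \ref{stacks}, says that long stacks have superpolynomially many punctures.

\begin{proposition}\label{bound}
For every integer $p\geq1$ there is a constant $C_p$ such that every stack of length $N$, for any symmetric link, has at least $N^{p+1}/C_p$ punctures.
\end{proposition}

Symmetry is essential here: a chain of $N$ small rings running around a solid torus admits $N$ disjoint meridian disks, each meeting a single ring in two points. The second proposition is proved in Section \ref{holder}.

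\begin{proposition}\label{construction}
Let $\sigma$ be as in Theorem \ref{main}, and let $\Sigma$ be a two-dimensional component of its fixed set. Suppose that $M\setminus\Sigma$ is not locally simply connected at some point of $\Sigma$. Then there are an integer $p$ and symmetric links having stacks of arbitrarily large length $N$ with at most $N^p$ punctures.
\end{proposition}

The idea of counting the intersections of a symmetric link with many parallel disks comes from \cite{FS}. Our cut-and-paste arguments are modelled on those behind the equivariant Dehn lemma \cite{MY81}, and Lemma \ref{graph} is in the spirit of Kneser--Haken finiteness.

\begin{remark}
We do not prove the full Gap Conjecture. General subexponential moduli are not treated, nor are periodic maps fixing curves. In particular, Theorem \ref{main} does not contain the part of \cite{Gr} concerning rotations.
\end{remark}

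\section{Proof of Theorem \ref{main}}\label{reduction}

Homology is taken with coefficients in $\mathbb Z/2$ throughout.

\subsection{Smith theory}\label{smith}

The fixed set of a nontrivial involution of a connected 3-manifold is a disjoint union of topological manifolds. The involution reverses orientation near fixed surfaces and isolated fixed points, and preserves it near fixed curves (see \cite{Br,Pa}). We need the following approximation theorem, which for reflections goes back to Craggs \cite{Cr}.

\begin{theorem}[{\cite[Theorem 1.1]{Pa}}]\label{pardon}
Every continuous action of a finite group on a smooth 3-manifold is a uniform limit of smooth actions.
\end{theorem}

Let $x$ lie on a fixed surface $\Sigma$ of $\sigma$. Choose an open coordinate ball $B\subset\mathbb R^3$, centered at $x$, which meets the fixed set only in $\Sigma$. The component $\Sigma_0$ of $\Sigma\cap B$ containing $x$ separates $B$ into two sides $U$ and $V$. Near $x$ these sides are locally connected and exchanged by $\sigma$.

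\begin{lemma}\label{mirror}
There is a ball $B_0$ around $x$ with the following property. Let $\tau$ be a smooth involution close enough to $\sigma$, and put $\Omega=B_0\cup\tau B_0$. Then the fixed points of $\tau$ in $\Omega$ lie on one connected fixed surface $\Sigma'$, properly embedded in $B$, and $\tau$ exchanges the two sides of $\Sigma'$ in $\Omega$.
\end{lemma}

\begin{proof}
Choose concentric balls $B_0,\dots,B_5\subset B$ with $\overline{B_j\cup\sigma B_j}\subset B_{j+1}$. The sets $\Omega_j=B_j\cup\tau B_j$ are invariant, and each inclusion $\Omega_j\subset\Omega_{j+1}$ is null-homotopic. For an invariant open set $X$ with fixed set $F$, we have the Smith exact sequence \cite[Chapter III]{Br}
\[H_{k+1}(X/\tau,F)\to H_k(X/\tau,F)\oplus H_k(F)\to H_k(X).\]
For $X=\Omega_0$ and $k=0$, take a class in the middle group whose image has augmentation zero. After each inclusion it lifts one degree higher. Since $H_4=0$, it vanishes in $\Omega_4$.

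It follows that $\tau$ has a fixed point in $\Omega_4$, and that all fixed points in $\Omega_0$ lie in one component $\Sigma'$ of the fixed set in $B$. Applying the first statement at small scales around two points of $\Sigma\cap B_0$, we see that $\Sigma'$ is not a point. As $\tau$ reverses orientation, $\Sigma'$ is a surface. Finally, $\tau$ exchanges its sides locally, and every component of $\Omega\setminus\Sigma'$ is adjacent to $\Sigma'$.
\end{proof}

\subsection{Tame embeddings}

A subset of $M$ is \emph{tame} if some homeomorphism of $M$ carries it to a polyhedron. We say that $M\setminus\Sigma$ is \emph{locally simply connected} at $x\in\Sigma$ if, for every neighborhood $Y$ of $x$, all loops of $M\setminus\Sigma$ close enough to $x$ are null-homotopic in $Y\setminus\Sigma$.

\begin{theorem}[\cite{Bi61}]\label{bing}
A closed surface $\Sigma$ in a triangulated 3-manifold $M$ is tame if $M\setminus\Sigma$ is locally simply connected at each point of $\Sigma$.
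\end{theorem}

\begin{theorem}[{\cite[Corollary 2.3]{KL}}]\label{kl}
An action of a finite cyclic group on a closed 3-manifold is conjugate to a smooth action if the fixed set of every subgroup is tame.
\end{theorem}

\subsection{Reducing Theorem \ref{main} to two propositions}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The stacks given by Proposition \ref{construction} would contradict Proposition \ref{bound} as soon as $N>C_p$. Hence $M\setminus\Sigma$ is locally simply connected along $\Sigma$, and $\Sigma$ is tame by Theorem \ref{bing}.

If $\sigma$ reverses orientation, its fixed set consists of such surfaces and finitely many points, so Theorem \ref{kl} applies. A tame sphere in $S^3$ bounds two balls, so a reflection in it is conjugate to a linear one.
\end{proof}

\section{Stacks of disks}\label{stacks}

In this section we prove Proposition \ref{bound}. Fix $p$ and a symmetric link having a stack. The \emph{quality} of a stack with length $N$ and $Na$ punctures is $N^p/a$. Every disk has a puncture, so $N$ is at most the number of components of $L$, and the quality attains a maximum $\Lambda$. We must bound $\Lambda$ in terms of $p$.

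We assume that $\Lambda$ is large and work with a stack of quality $\Lambda$. Thus $N$ is large and $1\leq a\leq N^p$. The letter $C$ denotes constants depending only on $p$, and $\varepsilon=1/1000$.

The disks cross their mirror images along families of parallel circles. Extremality will show that, in most disks, a circle enclosing few punctures belongs to a short family. An exchange argument on a random set of disks will then give a contradiction.

\subsection{An extremal stack}

Put $\D=\bigcup D_i$. We may assume that $\D$ is transverse to $\tau\D$ and that $L$ misses $\D\cap\tau\D$. Indeed, move the punctures off the fixed surface, make $\D$ transverse to that surface, and tilt $\D$ along the intersection curves. Elsewhere $\tau$ acts freely, and general position applies. Among such stacks of quality $\Lambda$, choose one for which $\D\cap\tau\D$ has the fewest components.

These components are called \emph{circles}. They cut $\D$ and $\tau\D$ into \emph{regions}. A closed curve $z\subset D_i$ bounds a \emph{lower disk} $\Delta(z)\subset D_i$, whose contents lie \emph{below} $z$. A region is \emph{plain} if it is an unpunctured annulus between two circles. Otherwise it is a \emph{node}. An \emph{edge} is a component of the union of the circles and the plain regions of $\D$, slightly thickened to an annulus.

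Each $D_i$ is thus a rooted tree of nodes and edges. The \emph{weight} of an edge is the number of punctures below it. The images of edges under $\tau$ are called \emph{mirror edges}.

\begin{lemma}\label{minimal}
(a) Every edge has positive weight.

(b) No plain region of $\tau\D$ has both ends on the same side of one edge.

(c) No circle is null-homotopic in $O\setminus(A\cup\tau A\cup L)$.
\end{lemma}

\begin{proof}
If (a) fails, some region $b$ of $\tau\D$ is an unpunctured disk. If (b) fails, let $b$ be the offending region. Let $b_0\subset\D$ be the disk or annulus with the same boundary as $b$. Replace $b_0$ by a parallel copy $b'$ of $b$, pushed towards the retained part of $\D$. This creates no puncture and removes the circles of $\partial b$.

New circles can only lie in $b'\cap\tau b'$. There is at most one near each component of $\partial b$, and only if $\tau b$ is the retained region adjacent to that component. This cannot happen at every component of $\partial b$, since then $\tau b=b_0$. So the number of circles has dropped, which is impossible.

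A compression of $\D\setminus L$ in $O\setminus(A\cup\tau A\cup L)$ would remove a puncture. So (c) follows from (a) and the loop theorem.
\end{proof}

By (a), there is a puncture between any two distinct nested edges. The \emph{descent} from an edge runs down that edge, stops at a puncture if the next node has one, and otherwise continues with a lightest child of this node. Such a node has at least two children, so the weight is at least halved at each step.

A \emph{class} is a component of the union of all edges and mirror edges. It is made of annuli crossing along core circles, so it is a circle bundle over a graph. The bundle is trivial, because $S^3$ contains no Klein bottle. Hence a class $c$ has a regular neighborhood $R_c=F_c\times S^1$, where $F_c$ is an orientable surface and the edges and mirror edges lie over proper arcs. We choose these neighborhoods disjoint, contained in $O\setminus(A\cup\tau A\cup L)$, and with $R_{\tau c}=\tau R_c$.

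\begin{lemma}\label{transversal}
Each component of $R_c\setminus\D$ is adjacent to at most two sides of edges. There is an annulus or torus $A_c\subset\operatorname{int}R_c$, made of fibers, which crosses every edge of $c$ exactly once, and such that all the lower disks leave $A_c$ on the same side.
\end{lemma}

We call this side the \emph{inner} side of $A_c$. If $A_c$ is an annulus, the first and last edges along it are called \emph{extreme}.

\begin{proof}
Let $b$ be a fibered annulus, with interior in $R_c\setminus\D$, joining curves $z,z'$ on distinct edges. These curves are not nested. Otherwise, replacing the part of $\D$ between them by $b$ would remove a puncture. So $\Delta(z)\cup b\cup\Delta(z')$ is a sphere. The rest of $A\cup\D$ is connected and lies on one side of it. Therefore $\Delta(z)$ and $\Delta(z')$ leave $b$ on the same side.

Cut $F_c$ along the arcs of the edges, and orient these arcs downwards. We have shown that two sides of arcs bordering the same piece have opposite signs with respect to its boundary orientation. For the two sides of a single arc this is automatic. So each piece has at most two such sides, and the pieces form a chain or a cycle. Take $A_c$ over a curve running through them in order.
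\end{proof}

\begin{lemma}\label{half}
Suppose that the lower ends of some edges of $c$ lie on one torus $T\subset\partial R_c$. Then at least half of these ends lie on an annulus $A'\subset T$ with $A'\cap\tau A'=\emptyset$.
\end{lemma}

\begin{proof}
This is clear if $\tau T\neq T$. Otherwise, the ends of edges and mirror edges on $T$ are cyclically ordered, and $\tau$ acts on this cycle as an involution fixing none of them. So the cycle splits into two intervals exchanged by $\tau$.
\end{proof}

\subsection{Slabs and sleeves}

Number the disks in their order along $A$. A \emph{slab} is the ball lying between $D_{2i-1}$ and $D_{2i}$. These two disks are its bottom and top \emph{faces}. A path or annulus \emph{traverses} a slab if it runs inside it from one face to the other. No arc of $L$ traverses a slab.

A \emph{sleeve} of class $c$ is a subannulus of $A_c$ which traverses a slab. The two edges that it joins are \emph{partners}. A sleeve and its two lower disks bound a ball in the slab. The \emph{weight} of the sleeve is the number of punctures on these two disks. Sleeves are ordered by inclusion of their balls.

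\begin{lemma}\label{above}
(a) A fibered annulus of $R_c$ which traverses a slab joins the two edges of a sleeve of class $c$.

(b) Let $e$ be an edge of class $c$ lying above a sleeve. The piece of $A_c$ entering the slab at $e$ does not return to the same face. So $e$ is extreme or is an edge of a sleeve.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{transversal}. A piece of $A_c$ returning to the same face would bound, together with its two disjoint lower disks, a ball missing the other face. No sleeve can start in this ball.
\end{proof}

Let $\cS$ be a set of $S$ classes. Their sleeves form a forest. The \emph{block} of a childless sleeve is its ball. The block of a sleeve of class $c$ with a single child, of class $c'$, is the part of the slab between the two sleeves. We call it an \emph{annular block of type $(c,c')$}.

Every block contains a \emph{screen}. By this we mean a connected surface, disjoint from $\D$ and $L$, which meets $\bigcup_{c\in\cS}A_c$ exactly in its boundary, and whose boundary consists of the cores of the one or two bounding sleeves. Indeed, no piece of $L$ or of these $A_c$ inside the block joins the two faces, so we can use a regular level of a separating function. In an annular block, both cores lie on the same component of this level. This is because the outer core is not null-homologous in the block: it links a loop which traverses the inner ball and closes up outside the slab.

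\begin{lemma}\label{spiral}
Among the sleeves of one class $c$, there are no $s_1,s_2,s_3$ such that $s_2$ is the only child of $s_1$ and $s_3$ is the only child of $s_2$.
\end{lemma}

\begin{proof}
If $A_c$ is a torus, then a path going down in $\D$ can cross it only once, so no two of its edges are nested. Suppose that $A_c$ is an annulus. Number the components $z_1,z_2,\dots$ of $A_c\cap\D$ in order, and write $\Delta_x=\Delta(z_x)$. We may assume that $s_1$ runs from $z_{i-1}$ to $z_i$ and that $s_2$ runs from $z_{j-1}$ to $z_j$, with $i<j$.

A screen in the block of $s_1$, together with the part of $A_c$ between its boundary curves, forms a closed surface. Let $V$ be the side of this surface containing the inner side of that part of $A_c$. Looking at the two corners shows that:
\begin{itemize}
\item $s_1$ and $s_2$ traverse the slab in the same direction;
\item the part of $A_c$ before $s_1$ lies outside $V$, and the part after $s_2$ lies inside $V$.
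\end{itemize}
Moreover, $\D$ meets $\partial V$ exactly in $z_i,\dots,z_{j-1}$, and going down it always enters $V$. So the disks $\Delta_i,\dots,\Delta_{j-1}$ are disjoint, and their union is $\D\cap V$. In particular $s_3$ comes after $s_2$, and runs from $z_{k-1}$ to $z_k$ for some $k>j$. The same argument shows that $\Delta_j,\dots,\Delta_{k-1}$ are disjoint.

The disks $\Delta_i$ and $\Delta_{j-1}$, with the part of $A_c$ between them, bound a ball $Y\subset V$. The intermediate disks cut $Y$ in order. At $z_j$, the annulus $A_c$ enters $Y$ through $\Delta_i$. If it leaves $Y$ through $\Delta_i$ before $z_{k-1}$, it enters the ball of $s_1$. It cannot traverse this ball, since that would give a sleeve below $s_2$ and contradict the disjointness of $\Delta_j,\dots,\Delta_{k-1}$. So it returns through $\Delta_i$. As $z_{k-1}$ lies on the other face, $A_c$ must cross $Y$ and reach $\Delta_{j-1}$. Hence there are indices
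\[j=m_i<m_{i+1}<\dots<m_{j-1}\leq k-1\qquad\text{with }z_{m_x}\subset\Delta_x .\]

For $i\leq x<j$, replace $\Delta_x\setminus\Delta_{m_x}$ by an annulus which runs in an inner collar $A_c\times[0,1]$, linearly from $z_x\times\{0\}$ to $z_{m_x}\times\{1\}$. These annuli are disjoint because $m_x$ increases with $x$. They miss the retained part of $\D$, because $z_i,\dots,z_{k-1}$ all lie in $\Delta_i\cup\dots\cup\Delta_{j-1}$, and none lies in the interior of a disk $\Delta_{m_x}$. We obtain a stack of the same length with fewer punctures, which is impossible.
\end{proof}

Consequently, in the forest of sleeves of $c$ and $\tau c$, a chain of only children has at most four members. So a downward closed subforest with $\lambda$ leaves has at most $8\lambda$ members.

\begin{lemma}\label{graph}
(a) The annular blocks of $\cS$ have at most $12S$ types $(c,c')$ with $c\neq c'$.

(b) After discarding at most $14S$ childless sleeves, the remaining ones are \emph{clean}: their lower disks contain no further edge of a class of $\cS$. We can select at least half of them so that no component of $L$ meets the top lower disks of two selected sleeves.

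Part (b) remains true, with $S+1$ in place of $S$, if we add $A$ to the surfaces $A_c$ and regard the slabs as the balls of its sleeves.
\end{lemma}

\begin{proof}
Let $H$ be the complement of a thin open neighborhood of the surfaces $A_c$, $c\in\cS$. By Alexander duality $b_1(H)\leq2S$. So the dual graph of any set of disjoint screens in $H$ has first Betti number at most $2S$.

(a) Take one screen for each unordered type. Their boundaries are distinct and nonzero in $H_1(\partial H)$, so no one or two of them separate a component of $H$. The dual graph therefore has at most $6S$ edges.

(b) Take the screens of all childless sleeves. None separates, so the dual graph has no vertex of valence one. Mark the vertices of valence at least three, and the at most $S$ vertices containing the outer side of some $A_c$. The marked vertices have total valence at most $14S$. Discard the sleeves whose screen is adjacent to one of them.

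A lower disk of a remaining sleeve starts in an unmarked vertex and misses all the screens. Going down, it could meet a surface $A_c$ only from the outer side. So it stays in this vertex. Each component of $L$ lies in a single vertex, and each unmarked vertex contains at most two of the top lower disks.
\end{proof}

\subsection{Consequences of extremality}

\begin{lemma}\label{nu}
There is a constant $C$ such that, with $\nu(t)=C(\Lambda t)^{1/p}$, the following holds for every class $c$. At most $\nu(t)$ disks $D_i$ contain an edge of $c$ of weight at most $t$, and at most $\nu(t)$ sleeves of $c$ have weight at most $t$.
\end{lemma}

\begin{proof}
We may assume that $t\geq1$. Consider $m$ edges of $c\cup\tau c$, of weight at most $t$, with no edge of $c\cup\tau c$ below them, and such that no component of $L$ meets two of their lower disks. We claim that $m\leq4(\Lambda t)^{1/p}$.

Half of these edges lie in one class, say $c$. Their lower ends lie on a single torus of $\partial R_c$. Otherwise two lower disks, joined by a fibered annulus in $R_c$, would form a sphere crossing a torus in exactly one nonseparating curve. By Lemma \ref{half} and Lemma \ref{minimal}(c), at least $m/4$ of the lower disks form a stack in $O\setminus(A\cup\tau A)$. Its quality is at most $\Lambda$, which proves the claim.

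For the first assertion, take one lowest edge in each of the disks concerned. For the second, the sleeves of $c$ and $\tau c$ of weight at most $t$ form a downward closed forest. Lemma \ref{graph}(b) and the claim bound its number of leaves, and Lemma \ref{spiral} then bounds its size.
\end{proof}

A \emph{family} is one of the following:
\begin{itemize}
\item a set of slabs;
\item a set of annular blocks for some $\tau$-invariant set of classes, lying in distinct slabs and having the same type $(c,c')$, with $c'\notin\{c,\tau c\}$.
\end{itemize}
If a family has $n$ members, each with at most $t$ punctures on its faces, we say that it has quality $n^p/t$. Let $\Lambda'$ be the maximum of $\Lambda$ and of the qualities of all annular families.

Given a family, the \emph{length} $\ell(c)$ of a class is the number of sleeves of $c$ inside its members, plus the same number for $\tau c$. The length of an edge is that of its class.

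\begin{lemma}\label{decay}
Suppose that a family has quality $n^p/t\geq\Lambda'/C$. Put $q=p^2+p+1$.

(a) For $\beta\geq1$, at most $C\beta^q$ classes have length at least $n/\beta$.

(b) For $u>0$, all but $C\nu(u)$ of the disks $D_i$ have the following property: for every $k\geq0$, their edges of weight at most $2^{-k}u$ have length at most $\varepsilon n/(k+1)^2$.
\end{lemma}

\begin{proof}
(a) Let $\cS$ be the set of these classes, and $S$ their number. Their sleeves inside the members form a forest with $m\geq Sn/2\beta$ vertices. Let $\eta>0$ be a small constant, and choose $b=C\beta^p$ so that $\nu(t/b)\leq\eta n/\beta$. We may assume that $S\geq b\beta/\eta$.

At most $n$ leaves lie above the lower sleeve of an annular member. The other leaves have disjoint balls inside the members, so at most $bn$ of them have weight greater than $t/b$. By Lemma \ref{nu}, the number of leaves is therefore at most
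\[n+bn+S\nu(t/b)\leq6\eta m .\]
Delete the leaves, the branch vertices and, in each annular member, the last vertex above its lower sleeve. What remains consists of at most $C\eta m$ chains, whose vertices have disjoint annular blocks inside the members. By Lemma \ref{spiral}, among any four consecutive blocks of a chain, one has a type $(c,c')$ with $c'\notin\{c,\tau c\}$. For small $\eta$, this gives at least $m/5$ such blocks.

Discard the blocks with more than $20nt/m$ punctures. There are at most $m/20$ of them. Next, by Lemma \ref{spiral}, a member contains at most $C(b+\lambda)$ sleeves of a given class $c$, where $\lambda$ counts those of weight at most $t/b$. Whenever $\lambda>b$, discard the blocks of all these sleeves. This removes at most $CS\nu(t/b)\leq m/20$ blocks.

At least $m/10$ blocks remain. By Lemma \ref{graph}(a), at least $n/C\beta$ of them have the same type, and each member contains at most $Cb$ of these. So there is an annular family with at least $n/C\beta b$ members, each having at most $40\beta t/S$ punctures. Its quality is at most $\Lambda'\leq Cn^p/t$. Hence $S\leq C\beta^{p+1}b^p\leq C\beta^q$.

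(b) By (a) and Lemma \ref{nu}, the number of exceptional disks is at most
\[\sum_{k\geq0}C(k+1)^{2q}\,2^{-k/p}\,\nu(u)\leq C\nu(u).\qedhere\]
\end{proof}

We now introduce a way of measuring paths. A path \emph{along} a face of a slab, or of a mirror slab, is always pushed slightly out of that slab. Suppose that a slab is cut into pieces by traversing annuli, and that a path avoids these annuli. Each visit of the path to the slab stays in one piece. It meets the top face an even number of times, unless it is a traversal or contains an endpoint of the path.

Suppose that $n$ surfaces are given, and that every loop in some open set meets all of them with the same parity. If a path in this set from $x$ to $y$ meets exactly $k$ of the surfaces an odd number of times, put
\[d(x,y)=\min(k,n-k).\]
This defines a pseudometric, with $d=\infty$ between different components. We will use the following consequence of the triangle inequality.
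\begin{quote}
$(\ast)$ Let $n$ be large, and let $y_i$, $i\in\mathbb Z/n$, be points. Suppose that $d(y_i,y_j)+2$ is at least the cyclic distance from $i$ to $j$, and that $d(\tau y_i,\tau y_j)\leq2$. Then $d(y_i,\tau y_i)\geq n/10$ for at least half of the indices $i$.
\end{quote}

\begin{lemma}\label{annular}
We have $\Lambda'\leq C\Lambda$.
\end{lemma}

\begin{proof}
Suppose that an annular family of type $(c,c')$ has quality $n^p/t=\Lambda'>\Lambda$. Then $n$ is large and $t\leq n^p$. For a member $Q$, let $e_Q$ be the top edge of its upper sleeve, and let $y_Q$ be a point along the lower end of $e_Q$.

The top face of $Q$ leads from this end to $R_{c'}$, through edges lying above the lower sleeve. By Lemma \ref{above}(b), none of these edges has class $c$, except in at most two members. So the other lower ends lie on the boundary of one component of $S^3\setminus R_c$, which is a single torus. By Lemma \ref{half}, at least $n/3$ of them lie on an annulus $A'$ disjoint from $\tau A'$. We retain these members.

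The top faces of two retained members, completed by parts of $A_c$ and $A_{c'}$, form a 2-cycle. So these faces define a pseudometric $d$ on $S^3\setminus(A_c\cup A_{c'})$. A path along the inner side of $A_c$ traverses the retained members once each, in order. On the other hand, $\tau A'$ traverses none of them. Indeed, by Lemma \ref{above}(a), such a traversal would require $\tau c=c$ and would start at the lower end of some $e_Q$, which lies on $A'$. By $(\ast)$, at least $n/6$ members satisfy
\[d(y_Q,\tau y_Q)\geq n/30 .\]

The node below $e_Q$ has either a puncture or a child whose lower disk lies in the face of $Q$. Join $y_Q$ to this puncture, or follow the descent from this child. The resulting path $P$ uses edges $e_0,e_1,\dots$, where $e_k$ has weight at most $2^{-k}t$. By Lemmas \ref{nu} and \ref{decay}(b), for all but $C\nu(t)$ members, no $e_k$ belongs to $c,c',\tau c$ or $\tau c'$, and $e_k$ has length at most $\varepsilon n/(k+1)^2$.

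For such a member, join $y_Q$ to $\tau y_Q$ by $P$, an arc of $L$, and $\tau P$. This path avoids $A_c\cup A_{c'}$. Its first two parts traverse no slab. By Lemma \ref{above}(a), the number of distinct members traversed along $\tau e_k$ is at most the length of $e_k$. Hence
\[d(y_Q,\tau y_Q)\leq2\varepsilon n+C\log n<n/30 .\]
Therefore $n/6\leq C\nu(t)$, that is, $n^p/t\leq C\Lambda$.
\end{proof}

\subsection{A random set of slabs}

From now on, lengths refer to the family of all slabs with at most $8a$ punctures. It has $n\geq N/4$ members, so Lemma \ref{decay} applies to it by Lemma \ref{annular}. Since $\nu(a/g)=CNg^{-1/p}$, we can fix a constant $g$ such that, in at least $n/2$ of these slabs, both faces have the property of Lemma \ref{decay}(b) with $u=a/g$. We call these slabs \emph{good}.

An edge is \emph{light} if its weight is at most $a/g$. A class is \emph{long} if its length exceeds $\varepsilon n$. There are at most $C$ long classes, and they have no light edge in a good slab. The \emph{main edges} of a good slab are the following edges, together with their partners:
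\begin{itemize}
\item the edges whose lower node has no puncture and no light child;
\item the extreme edges of long classes, and the edges of sleeves of long classes.
\end{itemize}
A good slab has at most $8g$ disjoint lower disks of weight greater than $a/g$. This bounds the number of edges of the first kind and, by Lemma \ref{spiral}, of the second kind. So a good slab has at most $h$ main edges, for a constant $h$.

For a class $c$ and a slab $W$, let $\ell_W(c)$ be the contribution of $W$ to $\ell(c)$.

\begin{lemma}\label{sample}
There are $\theta\in[N^{-1/2},1]$ and a set of $K\geq\theta n/3$ good slabs, called \emph{chosen}, with the following properties.

(a) Let $\cC$ consist of the long classes and of the classes $c$ such that $c\cup\tau c$ contains main edges of two different chosen slabs. Then $|\cC|\leq CK/\log N$.

(b) For every class $c$,
\[X_c:=\sum_{W\text{ chosen}}\min\big(\ell_W(c),2h+2\big)\leq2\theta\ell(c)+C\log N .\]
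\end{lemma}

\begin{proof}
Choose each good slab independently with probability $\theta$. Let $m_c$ be the number of main edges in $c\cup\tau c$, so that $\sum_cm_c\leq2hn$. The expectation of $|\cC|$ is at most $C+\sum_c\min(1,\theta^2m_c^2)$. Summing over dyadic values of $\theta$, we have
\[\sum_\theta\theta^{-1}\min(1,\theta^2m^2)\leq4m .\]
So for some dyadic $\theta\in[N^{-1/2},1]$, the expectation is at most $C\theta n/\log N$.

There are at most $2Na\leq2N^{p+1}$ classes. By Chernoff's inequality, both (b) and the bound on $K$ hold with probability close to one. Markov's inequality then gives (a).
\end{proof}

\subsection{Proof of Proposition \ref{bound}}

Let $W$ and $W'$ be chosen slabs, possibly equal. A \emph{square} is a torus made of four plain regions in a class of $\cC$, of the following form. Two of them lie in main edges of $W$ and traverse $\tau W'$. The other two lie in the mirror images of main edges of $W'$ and traverse $W$. A square bounds a component of $W\cap\tau W'$. Removing all these components cuts the chosen slabs and their mirror images into pieces, which we call \emph{chunks}.

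At a square there are an upper and a lower chunk of $W$, and an upper and a lower chunk of $\tau W'$. We exchange them: the lower chunk of $\tau W'$ is declared a \emph{successor} of the upper chunk of $W$, and the lower chunk of $W$ a successor of the upper chunk of $\tau W'$. Every chunk has exactly one predecessor, except for the $2K$ root chunks attached to $A$ or $\tau A$. A \emph{track} is a root chunk together with all its iterated successors. Each track is a finite tree, distinct tracks share no chunk, and $\tau$ permutes the tracks.

The top faces of the chunks of a track, joined by annuli on the squares, form a 2-chain bounded by a core of $A$ or $\tau A$. All paths below avoid $A$, $\tau A$ and the squares. The \emph{cost} of a path is the number of these $2K$ chains that it meets an odd number of times. Cost is subadditive and $\tau$-invariant. The $K$ tracks attached to $A$ define a pseudometric $d$ as above, which is bounded by the cost.

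Call an edge of a chosen slab an \emph{exit} if it is not main and its class is not long.

\begin{lemma}\label{exit}
Any point along an exit can be joined to a puncture at cost at most $18\varepsilon K+C\log^2N$.
\end{lemma}

\begin{proof}
We first show that a path along an edge of class $c$ costs at most $X_c+2$. By Lemma \ref{above}(a), every chunk that it traverses meets the edges of a mirror sleeve in $c$. In a given track, take a chunk closest to the root among those meeting the edges of a sleeve or mirror sleeve in $c$. This chunk does not begin at a square in $c$, since its predecessor would then have the same property. So it contains the upper ends of these edges, and hence a node. In each slab at most $h+1$ chunks contain a node. Thus at most $X_c$ tracks are involved, apart from the first and last visits of the path.

The node below an exit has a puncture or a light child. Go to this puncture, or follow the descent from this child. The path uses at most $C\log N$ edges. Since the slab is good, their lengths add up to at most $\varepsilon n+\sum_k\varepsilon n/(k+1)^2\leq3\varepsilon n$. The result now follows from Lemma \ref{sample}.
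\end{proof}

For a track $T$ attached to $A$, let $y_T$ be a point near $A$ along the top face of its root chunk.

\begin{lemma}\label{follow}
For all but $K/10$ of these tracks, $y_T$ can be joined at cost at most $C$ to a puncture, to a point along an exit, or to the mirror image of one of these.
\end{lemma}

\begin{proof}
\underline{Step 1: the path.} Choose a chunk of $T$ without successor. Its upper boundary lies in $A\cup\tau A$, or is parallel to a sleeve or mirror sleeve of a class of $\cC$. At or below it, choose a sleeve or mirror sleeve $s_T$ which is childless for $\cC$ together with $A$. Distinct tracks give distinct $s_T$, since the nodes below $s_T$ lie in the chosen chunk. By Lemmas \ref{graph}(b) and \ref{sample}(a), $s_T$ is clean for all but $CK/\log N$ tracks. We keep only these tracks.

Start at $y_T$ and go down along the faces of the successive chunks of $T$, towards $s_T$. At a square, pass to the successor by going around the square. This crosses no chunk other than the one being left. After $s_T$, continue down towards a puncture.

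Stop at a puncture, or as soon as the path runs along an edge which is not main, or traverses a chosen slab between two partner edges which are not main. Here and below, the same conventions apply to mirror images. In the last two cases we have reached an exit. Indeed, an edge at or above $s_T$ is extreme or is an edge of a sleeve, by Lemma \ref{above}(b), and such edges are main when their class is long. Below $s_T$ there is no edge of a class of $\cC$.

\underline{Step 2: the cost.} It is enough to show that these paths have total cost at most $CK$. By symmetry, consider a part running along a face of a chosen slab $W$. Apart from a bounded amount for each path, the cost comes from traversals of chosen mirror slabs $\tau W'$. There are three kinds of traversals.

\emph{Traversals passing through a node.} Each node visited is outermost or lies just below a main edge, and it lies in a single chunk. So there are at most $CK$ such traversals in total.

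\emph{Traversals inside a main edge whose class is not in $\cC$.} By the definition of $\cC$, we have $W'=W$. There is no square in this class, so these traversals involve at most $h$ chunks. The edge lies in a single chunk, so only one path uses it. The total contribution is at most $CK$.

\emph{Traversals inside a main edge $e$ whose class is in $\cC$.} Such a traversal follows a plain region $r\subset e$ which is not part of a square. Its ends $z,z'$ lie on mirror images $f,f'$ of main partner edges. We claim that some circle within two plain regions of $r$ is the first or last circle of a main edge, or of its mirror image. There are at most $CK$ such circles in the chosen slabs and their mirror images, so the claim finishes the proof.

Suppose that the claim fails. Then the region $b$ of $f$ entering $W$ at $z$ is plain. The edge $e$ lies at or above $s_T$. So, by Lemmas \ref{minimal}(b), \ref{transversal} and \ref{above}(b), the region $b$ traverses $W$ and ends at a circle $z_1$ on the partner $e'$ of $e$. The region of $e'$ entering $\tau W'$ at $z_1$ is also plain, and it ends at a circle $z_2$ on $f'$. Likewise, the regions of $f'$ entering $W$ at $z'$ and at $z_2$ are plain and join $e$ to $e'$.

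These last two regions lie on the same side of $b$. One is next to $b$ on $e$, and the other is next to $b$ on $e'$. Disjoint annuli joining $e$ to $e'$ occur in the same order on both edges, so the two regions coincide. Thus $r$ is part of a square, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
A path parallel to $A$ crosses the tracks attached to $A$ once each, in order. A path parallel to $\tau A$ crosses none of them. By $(\ast)$, we have $d(y_T,\tau y_T)\geq K/10$ for at least half of these tracks.

Lemmas \ref{exit} and \ref{follow} apply to one of them. They join $y_T$ to a point of $L$ by a path $P$ of cost at most $18\varepsilon K+C\log^2N$. This point is joined to its mirror image by an arc of $L$, which traverses no slab or mirror slab. Following $P$, this arc and $\tau P$, we obtain
\[\frac K{10}\leq36\varepsilon K+C\log^2N .\]
Since $K\geq N^{1/2}/12$, this is false for large $N$. Hence $\Lambda$ is bounded in terms of $p$.
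\end{proof}

\section{H\"older involutions}\label{holder}

In this section we prove Proposition \ref{construction}. We keep the notation of Section \ref{smith}, and use the Euclidean metric of the chart.

\subsection{Two lemmas on disks}

\begin{lemma}\label{round}
Let $B'$ be a sufficiently small ball centered at $x$. Every loop in $U\cap B'$ is homotopic there to a product of conjugates of smooth simple closed curves, each lying on a sphere centered at $x$.
\end{lemma}

\begin{proof}
Choose $B'$ so that $\Sigma\cap B'$ lies in an open disk $E\subset\Sigma_0$. By Alexander duality, the map $H_1(B'\setminus\Sigma_0)\to H_1(B\setminus\Sigma_0)$ factors through $H^1_c(E)=0$. So the loops of $U\cap B'$ are null-homologous in $U$.

Let $U'$ be a component of $U\cap B'$. Call \emph{leaves} the components of its intersections with the spheres centered at $x$. A leaf is closed in $U$, so every loop of $U'$ crosses it an even number of times. Thus every leaf separates $U'$.

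Consider the covering of $U'$ associated with the normal closure of all loops lying in leaves. For an open radial interval $I\subset U'$, let $U_I$ be the union of the leaves meeting $I$. This set is open and connected, and any lift of $I$ extends along the leaves to a section over $U_I$.

Cover $U'$ by a sequence of such sets, each meeting the union of the previous ones. Since leaves separate, this union meets the next $I$ in an interval, so it meets $U_I$ in a connected set. The sections can therefore be glued one after another, and the covering is trivial. Finally, the fundamental group of a leaf is generated by simple closed curves.
\end{proof}

\begin{lemma}\label{dehn}
Let $Z$ be a smooth 3-ball, $L\subset Z$ a properly embedded 1-manifold, and $J\subset\partial Z\setminus L$ a smooth simple closed curve. If $J$ bounds a singular disk meeting $L$ transversally in $k$ points, then it bounds a properly embedded disk meeting $L$ transversally in at most $k$ points.
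\end{lemma}

\begin{proof}
Let $\varphi:Z\to S^2$ be the Pontryagin--Thom map of a very thin framed tube around $L$. Consider the metrics $g_R=g+R^2\varphi^*g_{S^2}$, where $g$ is a fixed metric and all the data are products near $\partial Z$. The given disk has area at most $4\pi kR^2+O(R)$.

By \cite{MY82}, a null-homotopic simple closed curve on the mean convex boundary of a compact 3-manifold bounds an embedded least area disk. Let $D$ be such a disk for $J$ and $g_R$. Its area is at least $R^2$ times the area of $\varphi|_D$, counted with multiplicity. So for large $R$, some regular value $y$ of $\varphi|_D$, other than the base point, has at most $k$ preimages. An isotopy supported in the tube carries $\varphi^{-1}(y)$ to $L$.
\end{proof}

\subsection{Proof of Proposition \ref{construction}}

Suppose that local simple connectivity fails at $x$, say on the side $U$. There is then a small ball $Y\subset B_0$ centered at $x$ such that $U$ contains loops arbitrarily close to $x$ which are essential in $Y\cap U$. Choose concentric balls $Y',Y''$ with $\overline{Y''\cup\sigma Y''}\subset Y'$ and $\overline{Y'}\subset Y$.

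By Lemma \ref{round}, some simple closed curve $J\subset U$ on a very small sphere around $x$ is essential in $Y\cap U$. Take a spherical disk bounded by $J$, and cut it off on a small disk of $\Sigma$ by the Tietze extension theorem. This gives a singular disk in $Y''\cap\overline U$ with no singularity near its boundary. It misses $\sigma J\subset V$. By Dehn's lemma, $J$ bounds a smooth embedded disk $D\subset Y''\setminus\sigma J$. Thicken it to $D\times[0,1]\subset Y''$, so that the annulus $A=\partial D\times[0,1]$ lies in $U$ and $\sigma A$ misses $D\times[0,1]$.

These objects are now fixed, and constants may depend on them. Let $\delta>0$ be small. We assume that $\alpha\leq1$.

\medskip
\underline{Step 1: a graph which blocks $J$.} Let $X$ be the union of the closed cubes of the grid $\delta\mathbb Z^3$ which lie in $Y\cap U$ at distance at least $\delta$ from $\Sigma$. For small $\delta$, its interior contains $A$. Let $\Gamma$ be the union of the sides of those squares of $\partial X$ which meet $Y'$.

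A singular disk in $Y'\setminus\Gamma$ bounded by $J$ could be cut off on the open squares to give a disk in $X\subset Y\cap U$. So $J$ is essential in $Y'\setminus\Gamma$.

The graph $\Gamma$ has at most $C\delta^{-3}$ vertices, all within $5\delta$ of $\Sigma$. Join each vertex by a segment to a nearest point of $\Sigma$, called its \emph{foot}. A point of this segment at distance $r$ from the foot is at distance $r$ from $\Sigma$.

\medskip
\underline{Step 2: thin boxes avoiding the feet.} Put
\[N=\lfloor\delta^{-\alpha/2}\rfloor,\qquad\rho=\delta^5,\qquad\rho'=\rho^{2/\alpha}.\]
There are at most $C\delta^{-3}$ feet. So we can choose $s_1,\dots,s_N\in(0,1)$, spaced at least $1/3N$ apart, such that the boxes $Z_i=D\times[s_i-\rho,s_i+\rho]$ are at distance at least $\rho$ from all the feet. By the H\"older condition, the boxes miss both the $2\rho'$-neighborhood of the feet and its image under $\sigma$.

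\medskip
\underline{Step 3: the link.} By Theorem \ref{pardon}, we can choose a smooth involution $\tau$ as close to $\sigma$ as we wish, given $\delta$. Let $\Omega$ and $\Sigma'$ be as in Lemma \ref{mirror}. We extend $\tau$ from a closed ball containing $\Omega$ to a diffeomorphism of $S^3$. The set $\Gamma\cup A$ lies in a compact connected subset of $B\setminus\Sigma$, so we may assume that it lies on one side of $\Sigma'$.

For a vertex $v$ of $\Gamma$, the segment to its foot, followed by the image of this segment under $\sigma$, leads to the other side of $\Sigma'$. It meets $\Sigma'$ only very near the foot. Stopping at the first such point and perturbing, we obtain disjoint polygonal legs from the vertices to $\Sigma'$, which meet $\Gamma$ only at their initial points. They are straight outside the $\rho'$-neighborhood of the feet.

Slide each vertex along its leg onto $\Sigma'$, and separate the ends of the edges which meet there. The edges of $\Gamma$ become disjoint arcs with endpoints on $\Sigma'$. Outside the $2\rho'$-neighborhood of the feet, we can take these arcs to lie in a union $P\subset U$ of at most $C\delta^{-3}$ segments, at distance at least $\rho'$ from $\Sigma$.

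Let $L$ be the union of the arcs and their images under $\tau$, with corners rounded equivariantly. Its components are invariant and have diameter at most $C\delta^\alpha$. So $L$ misses $A$, and no component of $L$ meets two boxes. Moreover, $L\cap Z_i\subset P\cup\tau P$.

Put $O=Y''\cup\tau Y''$. Suppose that $J$ bounds a singular disk in $O\setminus L$. Apply $\tau$ to the part of this disk lying beyond $\Sigma'$. We get a disk on the same side of $\Sigma'$ as $J$, missing the arcs. Undoing the slides, which move points by at most $C\delta$, gives a disk in $Y'\setminus\Gamma$. This contradicts Step 1, so $J$ is essential in $O\setminus L$.

\medskip
\underline{Step 4: the disks.} Let $f:D\to D\times\{s_i\}$ be the inclusion. Since $\sigma$ is H\"older and $\tau$ is very close to it, $D$ has a triangulation with at most $\delta^{-C}$ triangles, on each of which both $f$ and $\tau f$ vary by less than $\rho'/10$.

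Where $f$ is within $\rho'/4$ of $P$, replace it by a generic piecewise linear approximation on this triangulation. Interpolate back to $f$ before distance $\rho'/2$ from $P$. Where $\tau f$ is within $\rho'/2$ of $P$, do the same to $\tau f$, and apply $\tau$ to the result.

The first change takes place in $U$ and the second in $V$, so they do not interfere. They occur near $\Sigma$ and move points by at most $C\rho^2$. So the new singular disk lies in $Z_i$ and has the same boundary. Each linear triangle meets each segment of $P$ at most once. Hence the new disk meets $L$ transversally in at most $\delta^{-C}$ points. By Lemma \ref{dehn}, there is a properly embedded disk $D_i\subset Z_i$ with the same boundary and at most $\delta^{-C}$ punctures.

The set $O$, the annulus $A$ and the disks $D_1,\dots,D_N$ form a stack. It has at most $N\delta^{-C}\leq N^p$ punctures, with $p$ independent of $\delta$. Letting $\delta$ tend to zero proves Proposition \ref{construction}.\qed

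\end{document}
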